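\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\newcommand{\sH}{\mathscr H}
\newcommand{\sK}{\mathscr K}
\newcommand{\sM}{\mathscr M}
\newcommand{\sO}{\mathscr O}
\newcommand{\sP}{\mathscr P}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sV}{\mathscr V}
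\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\Gor}{\mathrm{Gor}}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Tr}{Tr}

\title{The distribution of $a$-numbers of covers of the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $3\le d\le 5$ and a fixed large finite field $\FF_q$ of characteristic
$p>d$, we find the limiting distribution of the $a$-number of a degree $d$,
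genus $g$ cover of $\PP^1$ as $g\to\infty$. In particular, such a cover is
ordinary with limiting probability $\prod_{i=1}^{(d-1)(p-1)/2}(1-q^{1-2i})$.
We obtain the same distribution for smooth curves of bidegree $(n,d)$ on
$\PP^1\times\PP^1$ as $n\to\infty$, for every $d\ge3$ and every $p\nmid 2d$.
\end{abstract}

\maketitle

\section{Introduction}

Cais, Ellenberg and Zureick-Brown \cite{CEZB} asked how often a curve of large
genus over a fixed finite field is ordinary. This paper answers their question,
over large finite fields, for two standard families of covers of the line.
The \emph{$a$-number} $a(C)$ of a smooth projective curve in characteristic $p$
is the dimension of the kernel of the Cartier operator on $H^0(C,\omega_C)$.
The curve is ordinary exactly when $a(C)=0$.

Fix $d\ge3$ and a prime $p\nmid 2d$, and set $r:=(d-1)(p-1)/2$. For a sequence of
integers $\lambda=(\lambda_1\ge\dots\ge\lambda_r\ge0)$, put
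$|\lambda|:=\sum\lambda_i$. Give the bundle
\[
\sV_\lambda:=\bigoplus_{i=1}^r\sO(\lambda_i-1)\oplus\sO(-\lambda_i-1)
\]
its natural $\sO(-2)$-valued symplectic form, let $\Aut(\sV_\lambda)$ be its group
of symplectic automorphisms, and define
\[
\tau_q(\lambda):=\frac{\#\Sp_{2r}(\FF_q)}{\#\Aut(\sV_\lambda)(\FF_q)}
\prod_{i=1}^r(1-q^{1-2i}).
\]
These numbers sum to $1$. Let $\Hur_{d,g}$ be the moduli space of degree $d$
covers of $\PP^1$ by smooth genus $g$ curves with geometric monodromy group $S_d$.

\begin{theorem}[Theorem A]\label{t:A}
Let $3\le d\le5$ and $p>d$. There is a constant $q_0(d,p)$ such that, for every
power $q\ge q_0(d,p)$ of $p$ and every $a\ge0$,
\[
\lim_{g\to\infty}
\frac{\#\{C\in\Hur_{d,g}(\FF_q):a(C)=a\}}{\#\Hur_{d,g}(\FF_q)}
=\sum_{|\lambda|=a}\tau_q(\lambda).
\]
In particular, the proportion of ordinary covers tends to
$\prod_{i=1}^r(1-q^{1-2i})$. The same limits hold among simply branched covers.
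\end{theorem}

\begin{theorem}[Theorem B]\label{t:B}
Let $d\ge3$ and $p\nmid 2d$. There is a constant $q_0(d,p)$ such that, for every
power $q\ge q_0(d,p)$ of $p$ and every $a\ge0$, the proportion of smooth curves of
bidegree $(n,d)$ in $\PP^1\times\PP^1$ over $\FF_q$ with $a$-number $a$ tends to
$\sum_{|\lambda|=a}\tau_q(\lambda)$ as $n\to\infty$.
\end{theorem}

For example, a trigonal curve over a large field of characteristic $5$ is
ordinary with limiting probability $(1-q^{-1})(1-q^{-3})(1-q^{-5})(1-q^{-7})$.
Both theorems follow from Theorem~\ref{t:main}, which gives the distribution of a
finer invariant $\lambda$ with $|\lambda|=a(C)$.

\begin{remark}
The field $\FF_q$ stays fixed as the genus grows, and $q_0$ does not depend on
$a$. We do not make $q_0$ explicit, and we prove nothing for small $q$.
\end{remark}

\subsection{Motivation}

\subsubsection{Arithmetic motivation}
In \cite{CEZB}, a random principally quasi-polarized $p$-divisible group of large
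height is shown to have $a$-number $a$ with limiting probability
\begin{equation}\label{e:cezb}
q^{-\binom{a+1}2}\prod_{i=1}^a(1-q^{-i})^{-1}\prod_{i=1}^\infty(1-q^{1-2i}).
\end{equation}
The authors then ask whether families of curves, and rationally parametrized
families in particular, follow this law. Their data for plane curves over $\FF_3$
agree with it. Their hyperelliptic data do not: the proportion of ordinary curves
appears to tend to $1-3^{-1}$ over $\FF_3$ and to $(1-5^{-1})(1-5^{-3})$ over
$\FF_5$. They leave these truncated products unexplained.

Sankar \cite[Question 1.3]{San} posed the problem for an arbitrary family. She
solved it for Artin--Schreier covers and for superelliptic covers of prime degree
in characteristic $2$. Garton, Thunder and Weir \cite{GTW} found the distribution
of $a$-numbers for the curves $y^2=f(x)$ with $f$ cubefree in characteristic $3$,
where the Cartier operator is linear in $f$. These results all concern cyclic
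covers. For the families in Theorems~\ref{t:A} and \ref{t:B}, we know of no
earlier proof that a positive proportion of the curves are ordinary.

\subsubsection{Algebro-geometric motivation}
Our theorems show where a truncated product comes from. A cover $C\to\PP^1$
determines a symplectic bundle $\sV_C$ of rank $2r$ on a projective line, made
from Raynaud's locally exact differentials \cite{Ray}, with $h^0(\sV_C)=a(C)$. We
prove that each bundle occurs with frequency inversely proportional to its number
of automorphisms. The product $\prod_{i\le r}(1-q^{1-2i})$ is then the mass of the
generic bundle.

We do not treat $d=2$, but our formula with $r=1$ is the limit found in
\cite{GTW}, and with $r=2$ it matches the data of \cite{CEZB} over $\FF_5$. As
$r\to\infty$, only $\lambda=(1^a)$ contributes to
$\sum_{|\lambda|=a}\tau_q(\lambda)$, and the sum tends to \eqref{e:cezb}.

\subsection{Conjectures and questions}

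The bound $d\le5$ in Theorem~\ref{t:A} comes from the parametrizations we use,
and we expect it to be unnecessary.

\begin{conjecture}
The conclusion of Theorem~\ref{t:A} holds for all $d\ge3$, all $p>d$, and all
powers $q$ of $p$.
\end{conjecture}

\begin{question}
Can $q_0$ in Theorem~\ref{t:B} be chosen independently of $d$? If so, curves on
$\PP^1\times\PP^1$ over a fixed large field would obey \eqref{e:cezb} in the
iterated limit $n\to\infty$, $d\to\infty$.
\end{question}

\subsection{Idea of the proof}

Our covers are parametrized by open subsets $U$ of spaces of sections of vector
bundles on $\PP^1$. For Theorem~\ref{t:A} we use the parametrizations of Miranda,
Casnati--Ekedahl and Casnati \cite{Mir,CE,Cas}, in the form given by Landesman,
Vakil and Wood \cite{LVW}. We study the map $C\mapsto\sV_C$ from $U$ to the stack
$\Bun$ of symplectic bundles.

First we construct one section $\eta$ whose bundle is very unbalanced, and at
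which $U\to\Bun$ is smooth with a wide margin. Two familiar devices from the study
of rational curves enter here. One is to glue in nodes to gain deformations, as in
\cite{GHS}. The other is that the positive part of a tangent bundle is closed
under brackets, as in \cite{Shen}.

The multiples $u\eta$, for polynomials $u$ of moderate degree, form a large linear
space of very singular covers. We show that every limit of the bundles $\sV_C$ at
these covers is still very unbalanced. Artin vanishing then kills the low degree
cohomology of every sheaf on $\Bun$ extended by zero from a stratum of small
codimension. A random walk on the affine Weyl group converts this vanishing into a
point count which is very precise as $q\to\infty$. Finally, an exponential bound
on Betti numbers lets us fix $q$. This last step follows \cite{EVW}, and we use
Katz's bound \cite{Katz} in the way Sawin does in \cite{Saw}.

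\subsection{Outline of the paper}

Section~\ref{s:bun} proves a cohomological criterion for equidistribution in
$\Bun$. Section~\ref{s:exact} defines $\sV_C$, and Section~\ref{s:param} recalls
the parametrizations. We construct the special section in
Section~\ref{s:construct} and use it to verify the criterion in
Section~\ref{s:vanish}. The main theorem is proved in Section~\ref{s:main}.

\subsection{Notation}

Let $k:=\overline{\FF}_p$. Cohomology is taken over $k$, and $\ell\ne p$ is a
prime. Let $F:\PP^1\to P$ be the relative Frobenius, so $P$ is a projective line
with coordinate $t=x^p$. Put $K:=k(t)$ and $\partial:=d/dx$. A subscript $K$
denotes the generic fiber of a sheaf on $P$. The \emph{degrees} of a vector bundle
on a projective line are the degrees of its line bundle summands. Implied
constants depend only on $d$ and $p$, unless a subscript says otherwise.

\section{Background: symplectic bundles on the projective line}\label{s:bun}

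The goal of this section is Proposition~\ref{p:criterion}, which deduces
equidistribution from a vanishing statement.

Let $\Bun$ be the smooth stack over $\FF_p$ of rank $2r$ bundles on $P$ with a
perfect alternating $\omega_P$-valued form. Twisting by $\sO(1)$ identifies it
with the stack of $\Sp_{2r}$-bundles. Its points are the $\sV_\lambda$, and their
automorphism groups are smooth and connected. The stratum
$i_\lambda:\Bun_\lambda\to\Bun$ has codimension
\[
c(\lambda):=h^1(\fsp(\sV_\lambda))\ge2\lambda_1-1.
\]
Set
\[
\cI_\lambda:=i_{\lambda!}\Ql,\qquad \cG_\lambda:=Ri_{\lambda*}i_\lambda^!\Ql.
\]
These complexes are exchanged by $R\mathcal Hom(-,\Ql)$. We use the same symbols
for their pullbacks.

\subsection{Galleries}
We recall some standard facts on the affine flag variety of $\Sp_{2r}$; see
\cite{Fal}. Let $\mathbf W$ be the affine Weyl group and $\mathbf W_0$ the finite
Weyl group. A point of the affine flag variety, or \emph{chamber}, gives a bundle
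with a Borel reduction at one point. The isomorphism class of this pair is a coset
$\mathsf x\in\mathbf W_0\backslash\mathbf W$, which we call the \emph{state} of
the chamber. Let $\len\mathsf x$ be the least length in the coset.

\begin{enumerate}
\item The states lying over $\lambda$ form a double coset. Their lengths lie
between $c(\lambda)$ and $c(\lambda)+r^2$, and $c(\lambda)$ is attained. The sum
of $q^{-\len\mathsf x}$ over these states is
$\#\Sp_{2r}(\FF_q)/\#\Aut(\sV_\lambda)(\FF_q)$. The sum over all states is
$\prod_{i=1}^r(1-q^{1-2i})^{-1}$, by Bott's formula \cite{Bott}.
\item Let $s$ be a simple reflection. The chambers equal or $s$-adjacent to a
chamber of state $\mathsf x$ form a projective line. If $\mathsf xs=\mathsf x$,
they all have state $\mathsf x$. Otherwise exactly one has the longer of the
states $\mathsf x,\mathsf xs$, and the rest have the shorter.
\item Let $w$ be the shortest element in the double coset of $\mu$. Its Schubert
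cell $X_\mu\simeq\Aff^{c(\mu)}$ maps smoothly to $\Bun$. There is a $\Gm$-action
preserving states which contracts $X_\mu$ to a point over $\mu$.
\end{enumerate}

By (1), $\tau_q$ is the image of the probability measure on states proportional
to $q^{-\len\mathsf x}$. In particular $\tau_q(\lambda)$ is a polynomial in $1/q$.

Fix a reduced word $w=s_1\cdots s_{c(\mu)}$. A point of $X_\mu$ is a sequence of
chambers starting at the base chamber, in which the $i$th is $s_i$-adjacent to,
and distinct from, the one before. Following Deodhar \cite{Deo}, cut $X_\mu$ into
pieces by the sequence of states. By (2), a step from the state $\mathsf x$ is of
one of three kinds:
\begin{center}
\begin{tabular}{c|c|c}
condition & new state & choices of chamber\\ \hline
$\len\mathsf xs\le\len\mathsf x$ & $\mathsf xs$ & $\Aff^1$\\
$\len\mathsf xs>\len\mathsf x$ & $\mathsf x$ & $\Gm$\\
$\len\mathsf xs>\len\mathsf x$ & $\mathsf xs$ & a point
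\end{tabular}
\end{center}
So a random point of $X_\mu(\FF_q)$ gives a random walk on states, starting at the
trivial state. The walk moves down whenever it can, and moves up with probability
$1/q$ when it can. This is a Metropolis chain of the kind studied by Diaconis and
Ram \cite{DR}. Let $h_{\lambda\mu}$ be the polynomial for which
$h_{\lambda\mu}(1/q)$ is the probability of ending over $\lambda$.

Proper standard parabolic subgroups of $\mathbf W$ are finite. Hence there is an
$L=L(r)$ such that any $L$ consecutive letters of a reduced word include every
simple reflection. Mark $\lfloor c(\mu)/L\rfloor$ disjoint \emph{blocks} of $L$
consecutive letters in our word. We first show that the walk mixes.

\begin{lemma}\label{l:mix}
As $q\to\infty$, we have
$h_{\lambda\mu}(1/q)=\tau_q(\lambda)+O_\mu(q^{-\lfloor c(\mu)/L\rfloor/6})$.
\end{lemma}
\begin{proof}
Each step preserves the measure $q^{-\len\mathsf x}$. Start a second walk in this
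measure, so that it ends over $\lambda$ with probability $\tau_q(\lambda)$. Drive
both walks by the same coins, where each coin permits an upward move with
probability $1/q$.

Put $\theta:=\lfloor c(\mu)/L\rfloor/6$. Outside an event of probability
$O_\mu(q^{-\theta})$, the second walk starts at length less than $\theta$, and
fewer than $\theta$ coins permit an upward move. Then each walk changes state
fewer than $3\theta$ times. A nontrivial state has a descent, so a walk entering a
block in a nontrivial state changes state in that block. As there are $6\theta$
blocks, both walks enter some block in the trivial state. They agree from then on.
\end{proof}

The same decomposition describes the stalks of $\cG_\lambda$, as in \cite{KL}.

\begin{lemma}\label{l:stalk}
Put $\kappa:=c(\lambda)+r^2$. The trace of the Frobenius of $\FF_q$ on the stalk of
$\cG_\lambda$ at $\mu$ is $h_{\lambda\mu}(q)$. Each eigenvalue on the degree $i$
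cohomology of this stalk is a power $q^v$ with
\[
i\le c(\mu)+\kappa,\qquad 2v-i\le c(\mu),\qquad
2v\le2c(\mu)-\max\bigl(0,\lfloor c(\mu)/L\rfloor-\kappa\bigr).
\]
\end{lemma}
\begin{proof}
By the contraction in (3), the stalk is the cohomology of $X_\mu$ with supports in
the preimage of $\Bun_\lambda$. Consider a piece of this preimage with $\alpha$,
$\beta$ and $\gamma$ steps of the three kinds, in the order of the table. It is
smooth of codimension $\gamma$, and is a tower of $\Aff^1$-bundles and
$\Gm$-bundles. So it contributes terms with $i=2\gamma+j$ and $v=\gamma+j$, for
$0\le j\le\beta$, of total trace $q^\gamma(1-q)^\beta$. Its probability is
$q^{-\gamma}(1-q^{-1})^\beta$, which gives the first claim.

We have $\alpha+\beta+\gamma=c(\mu)$. The walk ends at length at most $\kappa$, so
$\gamma\le\alpha+\kappa$. No state is lengthened by every simple reflection, so
each block contains a step not of the second kind. Thus
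$\alpha+\gamma\ge\lfloor c(\mu)/L\rfloor$ and
$2\alpha\ge\lfloor c(\mu)/L\rfloor-\kappa$. The three inequalities follow.
\end{proof}

Suppose $T$ is a smooth variety of dimension $D$ with a smooth map to $\Bun$. The
first inequality says $\cG_\lambda[D+\kappa]\in{}^p\!D^{\le0}(T)$ for the perverse
$t$-structure. By duality,
\begin{equation}\label{e:perverse}
\cI_\lambda[D-c(\lambda)-r^2]\in{}^p\!D^{\ge0}(T).
\end{equation}

\subsection{A criterion for equidistribution}
Write $T_\lambda\subset T$ for the preimage of $\Bun_\lambda$.

\begin{proposition}\label{p:criterion}
There is an $\epsilon_1=\epsilon_1(r)>0$ with the following property for all $\nu$
large in terms of $r$. Let $T$ be a smooth $\FF_p$-variety of dimension $D$ with a
smooth map to $\Bun$. Suppose $H^i(T,\cI_\mu)=0$ whenever $i<\nu/2$ and
$c(\mu)\le\nu/4$. Then for each $\lambda$, as $q\to\infty$,
\[
\#T_\lambda(\FF_q)=\tau_q(\lambda)\,\#T(\FF_q)+O_T(q^{D-\epsilon_1\nu}).
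\]
\end{proposition}
\begin{proof}
Only finitely many strata meet the image of $T$. Let $\mathbb L:=[\Ql(-1)]$.
Lemma~\ref{l:stalk} gives
$[\cG_\lambda]=\sum_\mu h_{\lambda\mu}(\mathbb L)[\cI_\mu]$ in the Grothendieck
group of sheaves on $T$. Also $[\Ql]=\sum_\mu[\cI_\mu]$. Dualizing,
\[
[\cI_\lambda]=\sum_\mu h_{\lambda\mu}(\mathbb L^{-1})[\cG_\mu],\qquad
[\Ql]=\sum_\mu[\cG_\mu].
\]
Let $B_\mu$ be the trace of the Frobenius of $\FF_q$ on $H^*_c(T,\cG_\mu)$. The
trace formula gives
\begin{equation}\label{e:inversion}
\#T_\lambda(\FF_q)-\tau_q(\lambda)\#T(\FF_q)
=\sum_\mu\bigl(h_{\lambda\mu}(1/q)-\tau_q(\lambda)\bigr)B_\mu.
\end{equation}

An eigenvalue on $H_c^j(T,\cG_\mu)$ is $q^v$ times an eigenvalue on some
$H_c^{j-i}(T_{\mu'},\Ql)$, where $(i,v)$ comes from the stalk of $\cG_\mu$ at
$\mu'$. Put $c':=c(\mu')$, so that $\dim T_{\mu'}=D-c'$. By Deligne's bound and
Lemma~\ref{l:stalk}, the weight of this eigenvalue is at most
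\begin{equation}\label{e:weight}
\min\Bigl(j+c',\ 2D-\max\bigl(0,\lfloor c'/L\rfloor-c(\mu)-r^2\bigr)\Bigr).
\end{equation}
In particular $B_\mu=O_T(q^D)$. So Lemma~\ref{l:mix} bounds the terms of
\eqref{e:inversion} with $c(\mu)>\nu/(8L)$.

Now let $c(\mu)\le\nu/(8L)$. By Poincar\'e duality and our hypothesis, only
$j\le2D-\nu/2$ occurs. Use the first entry of \eqref{e:weight} when $c'\le\nu/4$
and the second when $c'>\nu/4$. For large $\nu$, all weights are then at most
$2D-\nu/(16L)$. Hence $B_\mu=O_T(q^{D-\nu/(32L)})$, which bounds the remaining
terms.
\end{proof}

\section{Defining the bundle of exact differentials}\label{s:exact}

In this section we attach a point of $\Bun$ to a cover and compute how it moves
with the branch points. We will need the construction for singular covers too.

\begin{definition}
Let $f:C\to\PP^1_S$ be finite locally free of degree $d$, and let
$\sM\subset f_*\sO_C$ be the kernel of the trace. Since $p\nmid d$, we have
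$f_*\sO_C=\sO\oplus\sM$. Taking $p$th powers gives a map
$\Phi:\sM^{(p)}\to F_*\sM$ of vector bundles on $P_S$. Let $\sC:\sB\to\sB'$ be the
map $\mathcal Hom(\Phi,\omega_P)$, and define $\sV_C:=\ker\sC$.
\end{definition}

By a \emph{node} we always mean a node with both branches \'etale over $\PP^1$.

\begin{lemma}\label{l:bundle}
\begin{enumerate}
\item If $C$ is smooth over $k$, then $\sV_C$ is a point of $\Bun$ and
$h^0(\sV_C)=a(C)$. Thus $a(C)=|\lambda|$ when $\sV_C\simeq\sV_\lambda$.
\item If $C$ has only nodes, then $\sC$ is surjective and $\sV_C$ is the bundle of
the normalization.
\item A family of covers with only nodes, over a normal variety $S$ and with
smooth generic fiber, gives a map $S\to\Bun$.
\end{enumerate}
\end{lemma}
\begin{proof}
For smooth $C$, duality identifies $\sC$ with the Cartier operator on
differentials of trace zero. So $\sV_C$ is the sheaf of locally exact
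differentials of trace zero, and $d$ identifies $\coker\Phi$ with $\sV_C$. By
\cite[\S4.1]{Ray}, the locally exact differentials on a smooth curve form a bundle
of rank $p-1$ on its Frobenius twist, and applying the Cartier operator to
$\varphi\,d\psi$ gives a perfect alternating pairing of $d\varphi$ with $d\psi$.
By duality for finite maps, its pushforward to $P$ has a perfect pairing, obtained
by applying the Cartier operator to $\Tr(\varphi\,d\psi)$. This pushforward is the
orthogonal sum of $\sV_C$ and the locally exact differentials of $\PP^1$. The
latter form the bundle $\sO(-1)^{p-1}$. This proves (1).

A function near a node is a pair of functions on the branches with the same value
there. Constants are $p$th powers, so normalizing does not change $\coker\Phi$.
In particular $\coker\Phi$ is locally free, which gives (2).

In (3), $\sV_C$ is a vector bundle by (2). Its form is defined and perfect outside
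a subset of codimension $2$ in $P_S$, hence everywhere.
\end{proof}

We say that $C$ has \emph{type} $\lambda$ if $\sV_C\simeq\sV_\lambda$.

\subsection{Vectors attached to branch points and nodes}
Suppose the fiber of $C$ over $x=b$ has exactly $d-1$ points. Near its double
point, the cover is $z^2=\pi(x)$ with $\pi(b)=0$, and a function has the form
$\varphi=\varphi_0(x)+\varphi_1(x)z$. The functional $\varphi\mapsto\varphi_1(b)$
kills $p$th powers. It therefore defines a nonzero vector $e_b$, up to scaling, in
the fiber of $\sV_C$ at $t=b^p$. This construction works in families.

Let $y=(y_1,y_2)$ be a pair of distinct points in an \'etale fiber of $C$. Gluing
them gives a node, and does not change $\sV_C$. We write $e_y$ for the vector
attached to this node. It corresponds to the functional
$\varphi\mapsto\partial\varphi(y_1)-\partial\varphi(y_2)$.

\subsection{Moving the branch points}\label{ss:ks}
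Let $C$ be smooth and simply branched. The derivation $\partial$ acts $K$-linearly
on $(\sV_C)_K=(\coker\Phi)_K$ and preserves the form. It is regular wherever the
cover is \'etale over $\Aff^1$. At a branch point $b$, take $z^2=x-b$. Then
\[
\partial z=\frac{z^{2p-1}}{2(t-b^p)}.
\]
So $\partial$ has a simple pole, whose residue has rank one and the same kernel as
the functional $e_b$. Identifying $\fsp(\sV_C)$ with
$\Sym^2\sV_C\otimes\omega_P^{-1}$, the residue is a nonzero multiple of $e_b^2$.
The operator $(x-b)\partial$ is regular.

Let $\sA_C$ be the bundle obtained from $\fsp(\sV_C)$ by adjoining $\partial$ at
each branch point, using a local coordinate at $\infty$ if needed. We have an
exact sequence
\begin{equation}\label{e:AC}
0\to\fsp(\sV_C)\to\sA_C\to\bigoplus_bT_b\PP^1\to0,
\end{equation}
where we send $-\partial$ to the tangent vector $\partial$.

\'Etale covers are rigid. So for any first order deformation of $C$, the induced
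deformation of $\sV_C$ has a \emph{canonical trivialization} away from the branch
points, and this trivialization respects the form. If $b$ moves with velocity
$\dot b$, the canonical trivialization differs by $\dot b\,\partial$ from the
local one which fixes $z$. Hence, up to sign, the class of the deformation in
$H^1(\fsp(\sV_C))$ is the image of $(\dot b)_b$ under the boundary map of
\eqref{e:AC}.

\section{Parametrizing covers by sections}\label{s:param}

We treat the two main theorems together, using a group $\Gamma$ with Lie algebra
$\fg$ and two representations $V$ and $E$.

\emph{Case A.} Here $3\le d\le5$ and $p>d$. Take $\dim E=d-1$. Let $E'$ have
dimension $2$ if $d=4$ and dimension $5$ if $d=5$. The group
$\Gamma\subset\GL(E)\times\GL(E')$ and the space $V$ are as follows.
\begin{center}
\begin{tabular}{c|c|c}
$d$ & $\Gamma$ & $V$\\ \hline
$3$ & $\GL(E)$ & $\Sym^3E\otimes\det E^\vee$\\
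$4$ & $\{(g,g'):\det g'=\det g\}$ & $E'^\vee\otimes\Sym^2E$\\
$5$ & $\{(g,g'):\det g'=(\det g)^2\}$ & $\wedge^2E'\otimes E\otimes\det E^\vee$
\end{tabular}
\end{center}
There is an open $V^{\Gor}\subset V$ such that $[V^{\Gor}/\Gamma]$ is the stack of
Gorenstein covers of degree $d$, and $\sM$ is the bundle associated to $E^\vee$
\cite[\S\S3--4]{LVW}.

\emph{Case B.} Here $d\ge3$ and $p\nmid2d$. Let $\Gamma=\Gm$ scale the space $V$
of binary forms of degree $d$. The zero scheme of the universal form is a degree
$d$ cover of $V^{\Gor}:=V-\{0\}$. Its bundle $\sM$ is associated to $E^\vee$,
where $E$ has dimension $d-1$ and weight $1$.

We use the following standard features of both cases. A central $\Gm\subset\Gamma$
acts on $V$ with weight $1$. The complement of $V^{\Gor}$ has codimension at least
$2$, so the multiplication on $\sO\oplus(E^\vee\otimes\sO)$ extends to all of $V$.
The discriminant $\Delta$ of this algebra is an irreducible homogeneous
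polynomial. The smooth points of $\{\Delta=0\}$ are the points of $V^{\Gor}$ whose
fiber has exactly $d-1$ points. In Case A we have $\dim\fg=\dim V$, and
$\Delta(v)$ is the determinant of the action map $\fg\to V$ at $v$, up to a
constant.

\subsection{Sections}
Let $\sP$ be a $\Gamma$-bundle on $\PP^1$. It is split, and so is defined over
$\FF_p$. Let $\sH$ and $\fg_\sP$ be the bundles associated to $V$ and $\fg$.
Twisting by $\sO(n)$ through the central $\Gm$ gives a $\Gamma$-bundle $\sP(n)$,
and replaces $\sH$ by $\sH(n)$. Call $\sP$ \emph{balanced} if $H^1(\fg_\sP)=0$. In
general, the degrees of $\sH$ differ from one another by $O(1+h^1(\fg_\sP))$.

Each $\eta\in H^0(\sH)$ gives a cover $C_\eta\to\PP^1$, and we write $\sC_\eta$
and $\sV_\eta$ for its Cartier map and bundle. The source $\sB$ and target $\sB'$
of $\sC_\eta$ depend only on $\sP$. The discriminant $\Delta(\eta)$ is a binary
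form of degree
\begin{equation}\label{e:m}
m=\deg\Delta\cdot\deg\sH/\dim V.
\end{equation}

Call $\eta$ \emph{good} at a point of $\PP^1$ if its value there lies in
$V^{\Gor}$ and $C_\eta$ is smooth above it. When counting simply branched covers,
we also require the fiber to have at least $d-1$ points. With either convention,
goodness is an open condition on the $1$-jet of $\eta$, and it holds wherever
$\Delta(\eta)$ vanishes to order at most $1$. Let $U_\sP\subset H^0(\sH)$ be the
open set of sections which are good everywhere. The map $U_\sP\to\Bun$ descends to
$U_\sP/\Gm$, because the cover is equivariant for the central $\Gm$.

The next statement is taken from \cite[\S7 and \S9]{LVW}. Its last assertion rests
on work of Miranda \cite{Mir} and Canning--Larson \cite{CL}.

\begin{proposition}\label{p:strata}
In Case A, the space $\Hur_{d,g}$ has dimension $m=2g+2d-2$. It is the disjoint
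union of locally closed strata $[U'_\sP/\Aut\sP]$. Here $\sP$ runs over the
bundles for which the bundle associated to $E$ has degree $g+d-1$, and
$U'_\sP\subset U_\sP$ is the locus with geometric monodromy $S_d$. A nonempty
stratum has codimension $h^1(\fg_\sP)-h^1(\sH)$. If it has $H^1(\sH)\ne0$, its
codimension is at least $(g+d-1)/d-4^{d-3}$.
\end{proposition}

We now pull \eqref{e:AC} back to the space of sections. It is convenient to allow
nodes.

\begin{definition}
Call $\eta$ \emph{nodal} if it takes values in $V^{\Gor}$, every fiber has at
least $d-1$ points, and the zeros of $\Delta(\eta)$ have order at most $2$. Then
$C_\eta$ has a node over each double zero, and its normalization $C$ is simply
branched over the simple zeros. Let $\sH^{\eq}\subset\sH$ be the sheaf of
variations $\dot\eta$ for which $d\Delta_\eta(\dot\eta)$ vanishes at the double
zeros. These are the variations which keep the nodes. Recording the motion of the
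branch points gives a surjection $\sH^{\eq}\to\bigoplus_bT_b\PP^1$. Pulling back
\eqref{e:AC} along it, we obtain
\begin{equation}\label{e:Aeta}
0\to\fsp(\sV_\eta)\to\sA_\eta\to F_*\sH^{\eq}\to0.
\end{equation}
\end{definition}

By \S\ref{ss:ks}, the boundary map of \eqref{e:Aeta} is, up to sign, the derivative
of $\eta\mapsto\sV_\eta$. It is surjective if $H^1(\sA_\eta)=0$.

\section{Constructing a special section}\label{s:construct}

In this section we work over $k$ and prove the following result. The proof is
completed in \S\ref{ss:special}, after three lemmas.

\begin{proposition}\label{p:special}
For every $J\ge1$ there are a balanced $\sP$ and a nodal section $\eta$ such that
$C_\eta$ has a type $\lambda$ with $\lambda_1\ge J$, and all degrees of $\sA_\eta$
are at least $J$.
\end{proposition}

In this section, simply branched covers are smooth and connected. Since $p$ is
odd, those of genus $g$ form a smooth space $\Hur^s_{d,g}$ of dimension
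$m=2g+2d-2$, with the branch points as local coordinates.

\subsection{Unbalanced covers with few quadrics}
We begin with an example.

\begin{lemma}\label{l:example}
There are simply branched covers of degree $d$ with $\lambda_1$ arbitrarily large.
\end{lemma}
\begin{proof}
Let $j\ge1$. For general polynomials $a_i$ of degree $ij$, consider the curve
\[
G(x,y):=y^d+a_1(x^p)y^{d-1}+\dots+a_d(x^p)+x=0
\]
in the total space of $\sO(pj)$. It is connected, \'etale over $\infty$, and smooth
elsewhere because $G_x=1$. Monic polynomials with at most $d-2$ distinct roots
have codimension $2$, so a dimension count shows that it is simply branched. The
exact form $dy=-dx/G_y$ is regular, and vanishes to order $(d-1)pj-2$ along the
fiber over $\infty$. So the exact forms $x^{pi}dy$ are regular for
$0\le i<(d-1)j$. Hence $r\lambda_1\ge|\lambda|\ge(d-1)j$.
\end{proof}

Fix a type $\lambda$ which occurs for a simply branched cover, and an integer $M$.
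For a simply branched $C$ of type $\lambda$, define
\[
I(C):=\{\xi\in H^0(\Sym^2\sV_C^\vee\otimes\sO(M)):
\xi(e_b)=0\text{ for every branch point }b\}.
\]
Call $C$ \emph{minimal} if $\dim I(C)$ is least among all such covers, of all
genera. By semicontinuity, minimality is an open condition on the type $\lambda$
locus of $\Hur^s_{d,g}$.

\begin{lemma}\label{l:nodes}
Minimal covers exist in arbitrarily large genus. If $C$ is minimal and
$\xi\in I(C)$, then $\xi(e_y)=0$ for all $y$.
\end{lemma}
\begin{proof}
Let $C$ be minimal of genus $g$, and let $l>c(\lambda)$. Choose pairs
$y_1,\dots,y_l$ in distinct \'etale fibers and glue each pair. The resulting cover
has type $\lambda$. Its versal deformation is smooth, and the $i$th node deforms
as $z^2=(x-x_i)^2-s_i$, where $s_1,\dots,s_l$ are part of a coordinate system.

By Lemma~\ref{l:bundle}(3), the type $\lambda$ locus is locally cut out by
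$c(\lambda)$ equations. So at most $c(\lambda)$ of the $s_i$ vanish identically on
a component of it through the origin. Choose a curve through the origin in this
component along which the other $s_i$ are generically nonzero. At a general point
of the curve, normalize the nodes which persist. This gives a simply branched
cover $C'$ of type $\lambda$ and genus at least $g+l-c(\lambda)$.

The type is constant along the curve, so the spaces
$H^0(\Sym^2\sV^\vee\otimes\sO(M))$ form a vector bundle on it. The vectors $e_b$
of $C'$ specialize to the vectors $e_b$ of $C$ and to the vectors $e_{y_i}$ of the
smoothed nodes. So the limit of $I(C')$ is a subspace of $I(C)$ whose members
vanish at those $e_{y_i}$. Since $C$ is minimal, $C'$ is minimal and this limit is
all of $I(C)$. This proves the first claim.

If some $\xi\in I(C)$ had $\xi(e_y)\ne0$ for one $y$, the same would hold for
infinitely many $y$. We could then choose the pairs with $\xi(e_{y_i})\ne0$ for
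all $i$, contradicting the previous paragraph.
\end{proof}

\subsection{Generating the symplectic Lie algebra}
We next show that the squares $e_y^2$ generate the generic fiber of $\fsp(\sV_C)$.

\begin{lemma}\label{l:lie}
Let $\fh\subset\fsp(\sV_C)_K$ be a Lie subalgebra over $K$. Suppose that every
quadratic form over $K$ which annihilates $\fh$ vanishes at $e_y$ for almost all
$y$. Then $\fh=\fsp(\sV_C)_K$.
\end{lemma}
\begin{proof}
Let $\Omega$ be an algebraic closure of $K$. Then
$k(x)\otimes_K\Omega=\Omega[\zeta]/(\zeta^p)$, with $\zeta=x\otimes1-1\otimes x$.
Since $k(C)=k(x)\otimes_Kk(C)^p$, we have
\[
(\sV_C)_\Omega=B\otimes\Lambda,\qquad
B:=\bigl(\Omega[\zeta]/(\zeta^p)\bigr)/\Omega,\qquad
\Lambda:=\Bigl\{u\in\Omega^d:\sum u_i=0\Bigr\}.
\]
The form is the tensor product of the dot product on $\Lambda$ with a form on $B$
which pairs $\zeta^i$ only with $\zeta^{p-i}$. For $u\in\Lambda$, write $u^2$ for
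the operator $u'\mapsto(u\cdot u')u$.

The generic vectors $e_y$ are the vectors $\zeta^{p-1}\otimes u$, with $u$ a
difference of two standard basis vectors. Up to scaling, the square of such a
vector is the operator
\[
\zeta^{p-1}\partial\otimes u^2
=\sum_{i=0}^{p-1}(1\otimes x)^{p-1-i}\,(x^i\partial\otimes u^2).
\]
By hypothesis it lies in $\fh_\Omega$. The operators $x^i\partial\otimes u^2$ are
defined over the separable closure of $K$, over which $1,x,\dots,x^{p-1}$ are
linearly independent. So each of them lies in $\fh_\Omega$. These $u^2$ span
$\Sym^2\Lambda$. Hence $\fh_\Omega$ contains $\theta\otimes u^2$ for every
derivation $\theta$ of $\Omega[\zeta]/(\zeta^p)$ and every $u\in\Lambda$.

Let $u,u'\in\Lambda$ be isotropic with $u\cdot u'=1$. The spaces
$\Sym^2(B\otimes\langle u,u'\rangle)$, over all such pairs, span
$\Sym^2(B\otimes\Lambda)$. So it is enough to show that $\fh_\Omega$ contains
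\[
\Sym^2(B\otimes\langle u,u'\rangle)
=\Sym^2(B\otimes u)\oplus\mathfrak{gl}(B)\oplus\Sym^2(B\otimes u').
\]
If $X^2=0$, then $[X,[X,e^2]]=2(Xe)^2$. Apply this with $X=\partial\otimes u^2$
and $X=\partial\otimes u'^2$, starting from $e=\zeta^{p-1}\otimes u'$ and
$e=\zeta^{p-1}\otimes u$. By descending induction, $\fh_\Omega$ contains
$(\zeta^i\otimes u)^2$ and $(\zeta^i\otimes u')^2$ for $1\le i\le p-1$.

The brackets $[(\zeta^i\otimes u)^2,(\zeta^{p-i}\otimes u')^2]$ span the diagonal
matrices in $\mathfrak{gl}(B)$. As $p$ is odd, it follows that
$\fh_\Omega\cap\mathfrak{gl}(B)$ is spanned by matrix units. It also contains
$[\theta\otimes u^2,\zeta\partial\otimes u'^2]$, which acts on $B\otimes u$ as
$\theta\circ\zeta\partial$. For $\theta=\partial$ and $\theta=\zeta^2\partial$
these are the operators $\zeta^i\mapsto i^2\zeta^{i\mp1}$. So $\fh_\Omega$
contains every matrix unit next to the diagonal, and hence all of
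$\mathfrak{gl}(B)$. The other two summands are irreducible under
$\mathfrak{gl}(B)$ and meet $\fh_\Omega$, so they lie in $\fh_\Omega$ too.
\end{proof}

\subsection{Proof of Proposition~\ref{p:special}}\label{ss:special}

By Lemma~\ref{l:example}, fix a type $\lambda$ which occurs and has
$\lambda_1\ge J$. Put $c:=c(\lambda)\ge J$. Choose a constant $A$ large in terms
of $d$ and $p$, and then $M$ large in terms of $A$ and $c$. By
Lemma~\ref{l:nodes}, choose a minimal cover whose genus $g$ is large in terms of
all of these. Let $X_0$ be a component through it of the type $\lambda$ locus in
$\Hur^s_{d,g}$. Then $\dim X_0\ge m-c$, and a general point of $X_0$ is minimal.

We define a variety $X$, a bundle of Lie algebras $\fl$ on $P$, and a bundle $\sA$
for each point of $X$.

\emph{In Case B}, let $X:=X_0$, $\fl:=\fsp(\sV_\lambda)$ and $\sA:=\sA_C$.

\emph{In Case A}, let $\sP$ be the bundle of a general point of $X_0$. As $g$ is
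large, Proposition~\ref{p:strata} gives $H^1(\sH)=0$ and $h^1(\fg_\sP)\le c$. Let
$X$ be the preimage of $X_0$ in $U_\sP$. Put
$\fl:=\fsp(\sV_\lambda)\oplus F_*\fg_\sP$ and $\sA:=\sA_\eta$. The map
$\gamma\mapsto-\gamma\cdot\eta$ identifies $\fg_\sP$ with the kernel of
$\sH\to\bigoplus_bT_b\PP^1$.

In both cases, let $\widetilde X$ be the space of points of $X$ together with a
symplectic isomorphism $\iota:\sV_\lambda\to\sV_C$. Shrink it so that it is smooth,
its covers are minimal, and $\sA$ has constant splitting type. Then
$\dim\widetilde X\ge m-c$. At each point, $\fl$ is a subsheaf of $\sA$ of colength
$m$, and the degrees of $\fl$ are $O(c)$.

\begin{lemma}\label{l:gap}
All degrees of $\sA$ are at least $c$.
\end{lemma}
\begin{proof}
Suppose not. By the pigeonhole principle, there is an $H=A^ic$ with
$0\le i\le\operatorname{rk}\sA$ such that no degree of $\sA$ lies in $[H,AH)$. Let
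$\sA^+$ be the sum of the summands of degree at least $AH$. Then
$\sQ:=\sA/\sA^+$ is nonzero, with all degrees less than $H$. Put
$\fh:=\fl\cap\sA^+$. We will show that $\fh_K=\fl_K$, which contradicts $\sQ\ne0$.
The implied constants below do not depend on $A$.

The bundle $\fl/\fh$ is both a quotient of $\fl$ and a subsheaf of full rank in
$\sQ$. Hence the degrees of $\fl/\fh$, $\fh$ and $\sQ$ are all $O(H)$, and
$\fl/\fh$ has colength $O(H)$ in $\sQ$. In particular $\Hom(\fh,\fl/\fh)$ has
dimension $O(H)$. So the rational map $\widetilde X\dashrightarrow\Quot(\fl)$
given by $\fh$ has image of dimension $O(H)$. We may therefore choose a smooth
locally closed $X'\subset\widetilde X$ of dimension at least $m-O(H)$ on which
$\fh$ is constant. We work at a general point of $X'$.

\emph{Step 1: $\fh_K$ is a Lie subalgebra.}
A vector field $v$ on $X'$ extends uniquely to a derivation of the function field
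of the universal curve which kills $x$. This gives a flat connection $\nabla$
along $X'$ on $(\sV_C)_K$, inducing the canonical trivialization of
\S\ref{ss:ks}. Put $\alpha_v:=\iota^{-1}\nabla_v\iota$. In Case B set
$\varpi(v):=\alpha_v$. In Case A write $v(\eta)=-\gamma_v\cdot\eta$ and set
$\varpi(v):=(\alpha_v,\gamma_v)$.

At a branch point $b$, the operator $\alpha_v+v(b)\partial$ is regular. So
$\varpi$ maps the tangent space of $X'$ to $H^0(\sA)$. This map is injective, since
$\varpi(v)$ determines the motion of the point of $X$ and then that of $\iota$.
Flatness of $\nabla$, and in Case A the identity $[v,v'](\eta)=vv'(\eta)-v'v(\eta)$,
give the Maurer--Cartan equation
\begin{equation}\label{e:mc}
[\varpi(v),\varpi(v')]=\varpi([v,v'])-v(\varpi(v'))+v'(\varpi(v)).
\end{equation}

Let $\Theta$ be the intersection of the image of $\varpi$ with $H^0(\sA^+)$. Since
$h^0(\sA)\le h^0(\fl)+m=m+O(H)$, the space $\Theta$ has codimension $O(H)$ in
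$H^0(\sA^+)$. A nonzero $K$-linear map $\beta$ defined on $\fh_K=\sA^+_K$ is
injective on some summand of $\sA^+$. Hence
\begin{equation}\label{e:star}
\beta\ne0\quad\Longrightarrow\quad\dim_k\beta(\Theta)\ge AH-O(H).
\end{equation}
As $A$ is large, this shows first that $\Theta$ spans $\fh_K$ over $K$.

At a general point, any two elements of $\Theta$ come from local vector fields
$v,v'$ on which $\varpi$ takes values in $\fh_K$. Since $\fh$ is constant, the last
two terms of \eqref{e:mc} lie in $\fh_K$. So the image of $[\Theta,\Theta]$ in
$\fl_K/\fh_K$ lies in $H^0(\sQ)$, which has dimension $O(H)$. For
$\theta\in\Theta$, apply \eqref{e:star} to $\beta=[\theta,-]\bmod\fh_K$. We find
$[\theta,\fh_K]\subset\fh_K$, and so $\fh_K$ is a subalgebra.

\emph{Step 2: $\fh_K$ surjects onto each summand of $\fl_K$.}
Let $\fl'$ be a summand, either $\fsp(\sV_\lambda)$ or $F_*\fg_\sP$. The kernel of
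$\fl'^\vee\to\fh^\vee$ has degrees $O(H)$. So the annihilator of the projection of
$\fh_K$ is spanned by maps $\xi:\fl'\to\sO(j)$ with $j=O(H)$. View such a $\xi$ as
a map on $\fl/\fh$. After multiplying by a nonzero form of degree $O(H)$, we may
assume that it extends to $\sQ$, and hence to $\sA$.

Suppose $\fl'=\fsp(\sV_\lambda)$. Regularity on $\sA$ means that $\xi$ kills each
residue $e_b^2$. Since $M$ is large, a nonzero multiple of $\xi$ lies in $I(C)$.
By Lemma~\ref{l:nodes} it vanishes at every $e_y$. The projection of $\fh_K$ is a
subalgebra by Step 1, so it is everything by Lemma~\ref{l:lie}.

Suppose $\fl'=F_*\fg_\sP$. Then $\xi$ factors through $F_*\sH$. The degrees of
$\sH$ are $m/\dim V+O(c)$, and $m$ is large compared to $H$. So $\xi=0$.

\emph{Step 3: $\fh_K=\fl_K$.}
In Case B this is Step 2. In Case A, the intersection of $\fh_K$ with
$\fsp(\sV_\lambda)_K$ is an ideal in this absolutely simple Lie algebra. If it
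were zero, $\fsp_{2r}$ would be a quotient of $\fg\otimes\Omega[\zeta]/(\zeta^p)$,
and hence of $\fg\otimes\Omega$. The simple quotients of $\fg$ have dimension at
most $24$, while $r\ge4$ gives $\dim\fsp_{2r}\ge36$. So $\fh_K$ contains
$\fsp(\sV_\lambda)_K$, and Step 2 gives $\fh_K=\fl_K$.
\end{proof}

\begin{proof}[End of the proof in Case A]
It remains to see that $\sP$ is balanced. By Lemma~\ref{l:gap} we have
$H^1(\sA_\eta)=0$, so $U_\sP\to\Bun$ is smooth at a general $\eta\in X$. Thus $X$
has codimension at least $c$ in $U_\sP$. By Proposition~\ref{p:strata},
\[
m-c\le\dim X_0\le m-h^1(\fg_\sP)-c.
\]
Hence $h^1(\fg_\sP)=0$.
\end{proof}

\begin{proof}[End of the proof in Case B]
Lemma~\ref{l:gap} gives a simply branched $f:C\to\PP^1$ of type $\lambda$ such
that the degrees of $\sA_C$ are at least $J$. Let $\mathscr N$ be a line bundle of
large degree on $C$, with general sections $u_0,u_1$. Define
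\[
\eta:=\operatorname{Norm}_{C/\PP^1}(u_1Y_0-u_0Y_1).
\]
This binary form cuts out the image of $C$ in $\PP^1\times\PP^1$. Since
$\mathscr N$ separates $1$-jets along each fiber of $f$, failing to be nodal over
a given point is a condition of codimension at least $2$ on $(u_0,u_1)$. So $\eta$
is nodal, and $C_\eta$ has normalization $C$.

Let $\sK$ be the kernel of $\sH^{\eq}\to\bigoplus_bT_b\PP^1$. Varying $u_0$ and
$u_1$ keeps the nodes and fixes the branch points. So the derivative of the norm
is a map $f_*\mathscr N^{\oplus2}\to\sK$. It is generically surjective, because
the $d$ linear factors of $\eta$ vary independently. The degrees of
$f_*\mathscr N$ tend to infinity with $\deg\mathscr N$, and so do those of $\sK$
and $F_*\sK$. The exact sequence $0\to F_*\sK\to\sA_\eta\to\sA_C\to0$ now shows
that the degrees of $\sA_\eta$ are at least $J$.
\end{proof}

\section{Vanishing of cohomology in a linear range}\label{s:vanish}

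We now verify the hypothesis of Proposition~\ref{p:criterion}. Fix a
$\Gamma$-bundle $\sP$, and let $n$ be large in terms of $\sP$. In this section and
the next, $\sH$ is the bundle associated to $\sP(n)$. We put
\[
S:=H^0(\sH),\qquad N:=\dim S,\qquad U:=U_{\sP(n)}\subset S.
\]
Let $U^\circ\subset U$ be the open set on which the map to $\Bun$ is smooth, and
let $T:=U^\circ/\Gm\subset\PP^{N-1}$. All of these are defined over $\FF_p$.

\begin{theorem}\label{t:vanish}
There is an $\epsilon_2>0$, independent of $\sP$, such that for all large $n$
there is a $\nu\ge\epsilon_2n$ with the following properties.
\begin{enumerate}
\item The set $U-U^\circ$ has codimension greater than $\nu$ in $S$.
\item We have $H^i(T,\cI_\mu)=0$ whenever $i<\nu/2$ and $c(\mu)\le\nu/4$.
\end{enumerate}
\end{theorem}

We will deduce this from a local statement along one linear subspace of $S$. Let
$j:U\to S$ be the inclusion.

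\begin{proposition}\label{p:local}
There is an $\epsilon_2>0$, independent of $\sP$, such that for all large $n$
there are a $\nu\ge\epsilon_2n$ and a linear subspace $\Sigma\subset S_k$ of
dimension $\nu+1$ with the following property. Each nonzero $\eta\in\Sigma$ has a
neighborhood in which $U^\circ=U$, and the stalk of $Rj_*\cI_\mu$ at $\eta$
vanishes whenever $c(\mu)\le\nu$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:vanish} assuming Proposition~\ref{p:local}]
The closure of $U-U^\circ$ is a cone containing no nonzero point of $\Sigma$. This
gives (1).

For (2), let $\mathcal F$ be the derived direct image of $\cI_\mu$ under
$T\to\PP^{N-1}$. It vanishes on $\PP\Sigma\simeq\PP^\nu$, so
\[
H^i(T,\cI_\mu)=H^i_c(\PP^{N-1}-\PP\Sigma,\mathcal F).
\]
Put $\kappa:=c(\mu)+r^2$. Direct image along an open immersion is left $t$-exact,
so \eqref{e:perverse} gives $\mathcal F[N-1-\kappa]\in{}^p\!D^{\ge0}$. By Artin
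vanishing \cite[\S4.1]{BBD}, the compactly supported cohomology of $\mathcal F$ on
an affine open vanishes in degrees below $N-1-\kappa$. The complement of
$\PP\Sigma$ is a union of $N-1-\nu$ affine opens. By Mayer--Vietoris, our group
vanishes for
\[
i<(N-1-\kappa)-(N-2-\nu)=\nu+1-\kappa.
\]
This range includes all $i<\nu/2$ when $c(\mu)\le\nu/4$ and $\nu$ is large.
\end{proof}

The rest of the section proves Proposition~\ref{p:local}. We work over $k$. Let
$J$ be large in terms of $d$ and $p$, and let $(\sP_1,\eta_1)$ be given by
Proposition~\ref{p:special}. It is important that the implied constants below
depend neither on $J$ nor on $\sP$, once $n$ is large.

\subsection{Defining the linear space}
Choose the coordinate $x$ so that $\Delta(\eta_1)$ is nonzero at $0$ and $\infty$.
For $\nu$ prime to $p$, let $\eta_\nu\in H^0(\sH_\nu)$ be the pullback of $\eta_1$
under $x\mapsto x^\nu$. It is nodal. Write $C_\nu$ for the normalization of its
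cover, and $\sV_\nu$, $\sA_\nu$ for $\sV_{\eta_\nu}$, $\sA_{\eta_\nu}$.

Away from $0$ and $\infty$, these two bundles are the pullbacks of $\sV_1$ and
$\sA_1$ under $t\mapsto t^\nu$. Globally, the pullback of $\sV_1$ is a subsheaf of
$\sV_\nu$, and comparing degrees shows that its colength is $2r(\nu-1)$. Near $0$
and $\infty$ we have $\sA_\nu=\fsp(\sV_\nu)\oplus F_*\sH_\nu$, and $F_*\sH_\nu$
contains the pullback of $F_*\sH_1$. So $\sA_\nu$ contains the pullback of $\sA_1$
twisted down by a divisor of degree $O(\nu)$. We conclude that
\begin{equation}\label{e:margin}
\begin{gathered}
\sV_\nu\text{ has a summand of degree at least }(J-1)\nu,\\
\text{all degrees of }\sA_\nu\text{ and }\sH_\nu^{\eq}
\text{ are at least }(J-O(1))\nu.
\end{gathered}
\end{equation}
The claim for $\sH_\nu^{\eq}$ follows from the one for $\sA_\nu$ by
\eqref{e:Aeta}.

Use splittings to trivialize $\sP_1$ and $\sP(n)$ over $\Aff^1$. Let $n_1$ be the
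largest degree of $\sH_1$. Let $\nu$ be the largest integer prime to $p$ for which
$\nu(n_1+1)$ is less than every degree of $\sH$. Then $\nu\ge n/(2n_1+2)$ for
large $n$. For a polynomial $u$ of degree at most $\nu$, multiplication by $u$
maps $\sH_\nu$ into $\sH(-\infty)$. Define
\[
\Sigma:=\{u\,\eta_\nu:u\in k[x],\ \deg u\le\nu\}\subset S.
\]

Fix $\eta=u\eta_\nu\ne0$. Let $Z$ consist of $\infty$ and the zeros of $u$. Away
from $Z$, the covers $C_\eta$ and $C_{\eta_\nu}$ are isomorphic. Let $W_0$ be the
part of the divisor of $\Delta(\eta)$ supported on $Z$; its support is all of $Z$.

Because $\sP_1$ is balanced, \eqref{e:m} shows that $\Delta(\eta_\nu)$ has degree
$\nu n_1\deg\Delta+O(\nu)$. By the choice of $\nu$, the same formula gives the
degree of $\Delta(\eta)$. At most $2\nu$ zeros of $\Delta(\eta_\nu)$ lie in $Z$.
Hence
\begin{equation}\label{e:small}
\deg W_0=O(\nu).
\end{equation}

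\subsection{Separating out the singularities}
We first fix a constant $\rho=\rho(d,p)\ge1$ with two properties.
\begin{itemize}
\item For any family of sections $\eta'$, the function $\Delta(\eta')^{p\rho}$ on
$P$ kills $\coker\sC_{\eta'}$.
\item The connection on the universal algebra over $\{\Delta\ne0\}\subset V$,
which comes from its being \'etale, has poles of order at most $\rho$ along
$\{\Delta=0\}$.
\end{itemize}
For the first, write $\eta'=\sum_{i<p}x^i\eta'_i(t)$ locally. The entries of
$\sC_{\eta'}$ and the function $\Delta(\eta')^p$ are fixed polynomials in $t$ and
the $\eta'_i$. The map $\sC_{\eta'}$ is surjective where $\Delta(\eta')^p\ne0$, so
the Nullstellensatz applies.

On an \'etale neighborhood $S'$ of $\eta$ in $S$, the divisor of $\Delta(\eta')$
splits into disjoint parts. These are a divisor $W$ deforming $W_0$, divisors of
degree $2$ deforming the double zeros outside $Z$, and a reduced remainder. We may
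assume $\eta'$ is nodal away from $W$. Let $s_1,\dots,s_l$ be the discriminants of
the degree $2$ parts.

Let $Y$ be the space of pairs $(W,\bar\eta)$, where $W$ is an effective divisor of
degree $\deg W_0$, and $\bar\eta$ is a section of $\sH|_{2p\rho W}$ with
$\Delta(\bar\eta)|_W=0$. Restriction and the $s_i$ give a map
\begin{equation}\label{e:toY}
S'\to Y\times\Aff^l.
\end{equation}
Define $\sH^{\eq}\subset\sH$ using only the double zeros outside $Z$. It contains
$u\sH_\nu^{\eq}$. So for large $J$, \eqref{e:margin} and \eqref{e:small} give
$H^1(\sH^{\eq}(-2p\rho W_0))=0$. This has two consequences. The pairs $(\eta',W)$
with $\Delta(\eta')|_W=0$ form an affine space bundle over $Y$, over which $S'$ is
\'etale. Moreover, the $ds_i$ are independent on its fiber at $\eta$. Hence
\eqref{e:toY} is smooth at $\eta$, with relative tangent space
\[
\mathbb T:=H^0(\sH^{\eq}(-2p\rho W_0)).
\]

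Shrink $S'$ and $Y$ so that \eqref{e:toY} is smooth and $Y$ is smooth, connected
and affine. Goodness along $W$ depends only on $\bar\eta$, and defines a dense
open $Y^\circ\subset Y$. The preimage of $U$ in $S'$ is the preimage of
$Y^\circ\times\Gm^l$. Choose a section $\sigma$ of the affine space bundle over
$Y$ passing through $\eta$. After shrinking, each $\sigma(y)$ is nodal away from
$W$, and the rest of its discriminant is disjoint from $W$.

\subsection{Extending the symplectic bundle}
The map to $\Bun$ is not defined at $\eta$. We resolve it by a modification pulled
back from $Y$.

Let $w$ be a local equation of the divisor on $P\times Y$ whose pullback under $F$
is $pW$. After shrinking $Y$, this divisor has an affine neighborhood on which $w$
is defined and $w^\rho$ kills $\coker\sC_\sigma$. On it, choose $R:\sB'\to\sB$
with $\sC_\sigma R=w^\rho$. Over $S'$ we have
$\sC_{\eta'}\equiv\sC_\sigma\bmod w^{2\rho}$. So we may define
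\[
\psi:=1+w^{-\rho}R(\sC_{\eta'}-\sC_\sigma),
\]
and then
\[
\sC_\sigma\psi=\sC_{\eta'},\qquad\psi\equiv1\bmod w^\rho.
\]
In particular $\psi$ is an automorphism of $\sB$ near $\{w=0\}$.

Over $Y^\circ$, the map $\sC_\sigma$ is surjective by Lemma~\ref{l:bundle}, so its
kernel gives a map $Y^\circ\to\Quot(\sB)$. Let $\widetilde Y$ be the normalization
of the closure of its graph. Then $\widetilde Y\to Y$ is proper, and is an
isomorphism over $Y^\circ$. The universal subsheaf $\sK\subset\sB$ is a vector
bundle on $P\times\widetilde Y$, and it injects into $\sB$ over each point of
$\widetilde Y$.

We have $\sK\subset\ker\sC_\sigma$. Away from $\{w=0\}$ this is an inclusion of
vector bundles which is an equality outside codimension $2$, so it is an equality.
Also, $w^\rho-R\sC_\sigma$ maps $\sB$ into $\sK$. Indeed, this holds over
$Y^\circ$, and $\sB/\sK$ is flat over $\widetilde Y$.

Put $\widetilde S:=S'\times_Y\widetilde Y$, which is normal. Define a vector
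bundle $\widetilde\sV$ on $P\times\widetilde S$ to be $\psi^{-1}\sK$ near
$\{w=0\}$ and $\ker\sC_{\eta'}$ elsewhere. Over $Y^\circ$ it is $\sV_{\eta'}$. Its
symplectic form is defined and perfect outside codimension $2$, hence everywhere.
We obtain a map
\begin{equation}\label{e:product}
\widetilde S\to\widetilde Y\times\Aff^l\times\Bun.
\end{equation}

\begin{lemma}\label{l:transverse}
If $J$ is large, then at each point of $\widetilde S$ over $\eta$ the bundle
$\widetilde\sV$ has a type $\lambda$ with $c(\lambda)>\nu$, and
\eqref{e:product} is smooth.
\end{lemma}
\begin{proof}
Fix such a point, and write $\widetilde\sV$ for the bundle there. At this point
$\psi=1$, and $w^\rho-R\sC_\eta$ acts on $\sV_\eta$ as $w^\rho$. Hence
$w^\rho\sV_\eta\subset\widetilde\sV\subset\sV_\eta$. The curve $C_\eta$ has
normalization $C_\nu$, and the discriminant lies in the conductor. Comparing
dualizing sheaves gives $\sV_\nu\subset\sV_\eta\subset w^{-1}\sV_\nu$ near $Z$.
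Altogether,
\begin{equation}\label{e:commensurable}
w^\rho\sV_\nu\subset\widetilde\sV\subset w^{-1}\sV_\nu
\end{equation}
near $Z$, and $\widetilde\sV=\sV_\nu$ elsewhere. By \eqref{e:margin} and
\eqref{e:small}, $\widetilde\sV$ has a summand of degree at least $(J-O(1))\nu$.
This proves the first claim.

Both sides of \eqref{e:product} are smooth over $\widetilde Y\times\Aff^l$. So for
the second claim we must show that the derivative
$\mathbb T\to H^1(\fsp(\widetilde\sV))$ is surjective.

We first compute it. Let $\dot\eta\in\mathbb T$. The canonical trivialization of
the resulting deformation is regular at the nodes outside $Z$, since $\dot\eta$
keeps them. We claim that it is also regular along $Z$. There it is induced by an
automorphism of $\sB[\varepsilon]$, with $\varepsilon^2=0$, which is congruent to
$1$ modulo $w^\rho$. This is because $\dot\eta$ vanishes on $2p\rho W_0$, while
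the connection has poles bounded by $\rho W_0$. The deformation also has the
regular trivialization $\psi^{-1}$, which is congruent to $1$ modulo $w^\rho$. The
two therefore differ by $1+\varepsilon\phi$, where $\phi\in w^\rho\End(\sB)$
preserves $\widetilde\sV_K$. Then
\[
\phi(\widetilde\sV)\subset w^\rho\sB\cap\widetilde\sV_K
=w^\rho\sV_\eta\subset\widetilde\sV,
\]
which proves the claim. By \S\ref{ss:ks}, the class of $\dot\eta$ is represented,
up to sign, by the principal parts $\dot b\,\partial$ at the branch points
$b\notin Z$.

By \eqref{e:small} and \eqref{e:commensurable}, there is a divisor $D$ on $P$ of
degree $O(\nu)$, supported on $F(Z)$, such that $F^*D\ge2p\rho W_0$ and
$\sA_{C_\nu}(-D)\subset\fsp(\widetilde\sV)$ near $F(Z)$. Consider the composite
\[
H^0(\sH_\nu^{\eq}(-F^*D))\to H^1(\fsp(\sV_\nu)(-D))\to H^1(\fsp(\widetilde\sV)).
\]
The first map is the boundary map of \eqref{e:Aeta} twisted by $-D$. It is
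surjective, because $H^1(\sA_\nu(-D))=0$ by \eqref{e:margin}. The second comes
from an inclusion of bundles of the same rank, so it is surjective too. The
composite sends $\dot\eta_\nu$ to the class of the principal parts
$\dot b\,\partial$ at the branch points outside $Z$, again up to sign. This is the
class of $u\dot\eta_\nu\in\mathbb T$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:local}]
The map $\widetilde S\to S'$ is proper, and is an isomorphism over $U$. So by
Lemma~\ref{l:transverse} we may shrink $S'$ until \eqref{e:product} is smooth.
This shows that $U^\circ=U$ near $\eta$.

Let $\tilde\jmath$ be the inclusion of the preimage of $U$ in $\widetilde S$. It
is the base change along \eqref{e:product} of the inclusion
$j':Y^\circ\times\Gm^l\to\widetilde Y\times\Aff^l$. By smooth base change and the
K\"unneth formula, $R\tilde\jmath_*\cI_\mu$ is the pullback of
$Rj'_*\Ql\boxtimes\cI_\mu$. If $c(\mu)\le\nu$, this vanishes at every point over
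$\eta$, since no such point has type $\mu$. Proper base change now shows that
$Rj_*\cI_\mu$ vanishes at $\eta$.
\end{proof}

\section{Proving the main result}\label{s:main}

Keep the notation of Section~\ref{s:vanish}, and let $U_\lambda\subset U$ be the
locus of type $\lambda$. Combining Proposition~\ref{p:criterion} with
Theorem~\ref{t:vanish}, we obtain an $\epsilon=\epsilon(d,p)>0$ such that, for
each large $n$,
\begin{equation}\label{e:largeq}
\#U_\lambda(\FF_q)-\tau_q(\lambda)\#U(\FF_q)=O_{\sP,n}(q^{N-\epsilon n})
\qquad\text{as }q\to\infty.
\end{equation}
It remains to fix $q$, and then to sum over $\sP$.

\subsection{Fixing the field}
We use the following case of \cite[Theorem 12]{Katz}. If an affine variety is cut
out in $\Aff^{j}$ by $j'$ equations of degree at most $\delta$, the sum of its
compactly supported Betti numbers is at most $3(\delta+2)^{j+j'}$.

\begin{lemma}\label{l:fixedq}
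There is a $q_0(d,p)$ such that, for fixed $q\ge q_0$, $\sP$ and $\lambda$,
\[
\#U_\lambda(\FF_q)=\tau_q(\lambda)\#U(\FF_q)+o(q^N)\qquad\text{as }n\to\infty.
\]
\end{lemma}
\begin{proof}
We express both counts using $O(n)$ equations of bounded degree in $O(n)$
variables.

On each of the two standard charts of $\PP^1$, failure of goodness is cut out by
fixed polynomials in $\eta$ and its derivative. Homogenize them to a common degree
$D=O(n)$, large enough that each vanishes at the point missing from its chart. We
get binary forms $f_1,\dots,f_s$ in $x_0,x_1$, with $s=O(1)$, which have no common
zero exactly when $\eta\in U$. Consider the equations
\[
\sum a_if_i=x_0^{2D},\qquad\sum b_if_i=x_1^{2D}
\]
in forms $a_i,b_i$ of degree $D$. They have no solution if $\eta\notin U$. If
$\eta\in U$, the map $(a_i)\mapsto\sum a_if_i$ is onto the forms of degree $2D$, so
the number of solutions is a fixed power of $q$.

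For $\eta\in U$, consider the injective maps $\phi:\sV_\lambda\to\sB$ with
$\sC_\eta\phi=0$. Since $\sV_\lambda$ and $\sV_\eta$ have the same rank and
degree, these are the isomorphisms of vector bundles $\sV_\lambda\to\sV_\eta$.
Their number is $0$ if $\eta\notin U_\lambda$. Otherwise it is a polynomial
$\alpha(q)$ depending only on $\lambda$. We count them by counting all $\phi$ and
subtracting those whose maximal minors vanish.

Recall that $\tau_q(\lambda)$ is a polynomial in $1/q$. For large $n$ and $q=p^j$,
the trace formula and Katz's bound now give
\[
\alpha(q)\bigl(\#U_\lambda(\FF_q)-\tau_q(\lambda)\#U(\FF_q)\bigr)
=\sum_im_i\beta_i^j,\qquad\sum_i|m_i|=O_\lambda(C^n).
\]
Here $C=C(d,p)$, the $m_i$ are nonzero integers, and the $\beta_i$ are distinct
nonzero complex numbers, all independent of $j$. Letting $j\to\infty$ in
\eqref{e:largeq} forces $|\beta_i|\le p^{\deg\alpha+N-\epsilon n}$. So the left
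side of \eqref{e:largeq} is $O_\lambda(C^nq^{N-\epsilon n})$ for every $q$. Take
$q_0>C^{1/\epsilon}$.
\end{proof}

\subsection{Counting good sections}
We also need a lower bound for the denominator.

\begin{lemma}\label{l:sieve}
After increasing $q_0$, for fixed $q\ge q_0$ and $\sP$ we have
$\#U(\FF_q)\ge q^N/2$ for large $n$. In Case A, all but $o(q^N)$ of these sections
give covers with geometric monodromy $S_d$.
\end{lemma}
\begin{proof}
A section with squarefree discriminant is good. The $1$-jets on which $\Delta$
vanishes to order at least $2$ have codimension $2$ among all $1$-jets. Let $n'$
be half the least degree of $\sH$, rounded down. The $1$-jets along any reduced
divisor of degree at most $n'$ can be prescribed freely. So the sections whose
discriminant has a multiple zero at a closed point of degree $j\le n'$ have total
proportion $O(\sum_jq^j\cdot q^{-2j})=O(1/q)$.

Every other section outside $U$ satisfies $\Delta(\eta)=f^2h$, with $h\ne0$ and
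$f$ monic and squarefree of degree greater than $n'$. The sections whose
discriminant has $n'$ distinct multiple zeros have dimension at most $N+n'-2n'$,
so the same bound holds for these triples $(\eta,f,h)$. For each degree of $f$,
they form an open subset of a variety given by $O(n)$ equations of bounded degree.
By B\'ezout's theorem, there are at most $C^nq^{N-n'}$ such triples over $\FF_q$,
for some $C=C(d,p)$. This proves the first claim.

For the second, suppose every cycle type occurs as the splitting type of an
\'etale fiber, and $\Delta(\eta)$ has a simple zero. The arithmetic monodromy
group then meets every conjugacy class, so it is $S_d$. The geometric monodromy
group is a normal subgroup containing a transposition, so it is $S_d$ too. At a
closed point of degree $j$, each splitting type has probability bounded below, and
a simple zero has probability $\gg q^{-j}$. For large $n$, the conditions at any
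fixed finite set of closed points are independent. Since the sum of $q^{-j}$ over
closed points diverges, the claim follows.
\end{proof}

\subsection{Summing over the strata}
We can now prove the main theorem.

\begin{theorem}\label{t:main}
Let $q\ge q_0(d,p)$ be a power of $p$, and fix $\lambda$.
\begin{enumerate}
\item If $3\le d\le5$ and $p>d$, the proportion of $C\in\Hur_{d,g}(\FF_q)$ with
$\sV_C\simeq\sV_\lambda$ tends to $\tau_q(\lambda)$ as $g\to\infty$. The same
holds among simply branched covers.
\item If $d\ge3$ and $p\nmid2d$, the proportion of smooth curves $C$ of bidegree
$(n,d)$ over $\FF_q$ with $\sV_C\simeq\sV_\lambda$ tends to $\tau_q(\lambda)$ as
$n\to\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
In Case B, the smooth curves of bidegree $(n,d)$ are the points of $U/\Gm$. So (2)
follows from Lemmas~\ref{l:fixedq} and \ref{l:sieve}.

For (1), note that covers with monodromy $S_d$ have no automorphisms. By
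Proposition~\ref{p:strata},
\[
\#\Hur_{d,g}(\FF_q)=\sum_\sP\frac{\#U'_\sP(\FF_q)}{\#\Aut(\sP)(\FF_q)},
\]
and likewise for covers of type $\lambda$ and for simply branched covers. The
group $\Aut\sP$ is connected of bounded rank, so its number of points is
comparable to $q^{\dim\Aut\sP}$. As $U'_\sP$ is open in an affine space, a stratum
of codimension $c$ contributes $O(q^{m-c})$.

The number of nonempty strata is bounded by a polynomial in $g$. Indeed, the
bundle associated to $E$ has positive degrees with sum $g+d-1$, and the bundle
associated to $E'$ is a subsheaf of its symmetric square, of fixed degree. So by
Proposition~\ref{p:strata}, the strata with $H^1(\sH)\ne0$ contribute $o(q^m)$.

Each remaining stratum has codimension $h^1(\fg_\sP)$. For given $g$, the number
of $\sP$ with $h^1(\fg_\sP)=c$ is bounded by a polynomial in $c$. So those with
$h^1(\fg_\sP)>c_0$ contribute $O(q^{m-c_0/2})$ in total.

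The bundles with $h^1(\fg_\sP)\le c_0$ are twists of finitely many fixed bundles.
By Lemmas~\ref{l:fixedq} and \ref{l:sieve}, the proportion of type $\lambda$ in
each of their strata tends to $\tau_q(\lambda)$. For every $g$ one of them is
balanced, and it contributes $\gg q^m$ by Lemma~\ref{l:sieve}. Letting
$g\to\infty$ and then $c_0\to\infty$ proves (1).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:A} and \ref{t:B}]
By Lemma~\ref{l:bundle}, a cover of type $\lambda$ has $a$-number $|\lambda|$. Sum
Theorem~\ref{t:main} over the finitely many $\lambda$ with $|\lambda|=a$. For $a=0$
the only term is $\lambda=0$, and $\Aut(\sV_0)=\Sp_{2r}$.
\end{proof}

\begin{thebibliography}{CEZB}

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux
pervers}, Ast\'erisque 100 (1982).

\bibitem[Bot]{Bott} R. Bott, \emph{An application of the Morse theory to the
topology of Lie-groups}, Bull. Soc. Math. France 84 (1956).

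\bibitem[CEZB]{CEZB} B. Cais, J. S. Ellenberg and D. Zureick-Brown, \emph{Random
Dieudonn\'e modules, random $p$-divisible groups, and random curves over finite
fields}, J. Inst. Math. Jussieu 12 (2013).

\bibitem[CL]{CL} S. Canning and H. Larson, \emph{Tautological classes on
low-degree Hurwitz spaces}, arXiv:2103.09902.

\bibitem[Cas]{Cas} G. Casnati, \emph{Covers of algebraic varieties II}, J.
Algebraic Geom. 5 (1996).

\bibitem[CE]{CE} G. Casnati and T. Ekedahl, \emph{Covers of algebraic varieties
I}, J. Algebraic Geom. 5 (1996).

\bibitem[Deo]{Deo} V. Deodhar, \emph{On some geometric aspects of Bruhat orderings
I}, Invent. Math. 79 (1985).

\bibitem[DR]{DR} P. Diaconis and A. Ram, \emph{Analysis of systematic scan
Metropolis algorithms using Iwahori--Hecke algebra techniques}, Michigan Math. J.
48 (2000).

\bibitem[EVW]{EVW} J. S. Ellenberg, A. Venkatesh and C. Westerland,
\emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture
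over function fields}, Ann. of Math. 183 (2016).

\bibitem[Fal]{Fal} G. Faltings, \emph{Algebraic loop groups and moduli spaces of
bundles}, J. Eur. Math. Soc. 5 (2003).

\bibitem[GTW]{GTW} D. Garton, J. L. Thunder and C. Weir, \emph{The distribution of
$a$-numbers of hyperelliptic curves in characteristic three}, arXiv:2403.00120.

\bibitem[GHS]{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally
connected varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem[Kat]{Katz} N. M. Katz, \emph{Sums of Betti numbers in arbitrary
characteristic}, Finite Fields Appl. 7 (2001).

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, \emph{Schubert varieties and
Poincar\'e duality}, Proc. Sympos. Pure Math. 36 (1980).

\bibitem[LVW]{LVW} A. Landesman, R. Vakil and M. M. Wood, \emph{Low degree Hurwitz
stacks in the Grothendieck ring}, with an appendix by A. Landesman and F. Scavia,
arXiv (2022).

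\bibitem[Mir]{Mir} R. Miranda, \emph{Triple covers in algebraic geometry}, Amer.
J. Math. 107 (1985).

\bibitem[Ray]{Ray} M. Raynaud, \emph{Sections des fibr\'es vectoriels sur une
courbe}, Bull. Soc. Math. France 110 (1982).

\bibitem[San]{San} S. Sankar, \emph{Proportion of ordinarity in some families of
curves over finite fields}, arXiv:1904.12173.

\bibitem[Saw]{Saw} W. Sawin, \emph{Square-root cancellation for sums of
factorization functions over short intervals in function fields}, Duke Math. J.
170 (2021).

\bibitem[She]{Shen} M. Shen, \emph{Foliations and rational connectedness in
positive characteristic}, J. Algebraic Geom. 19 (2010).

\end{thebibliography}

\end{document}
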